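# On self-similar blow up for the generalized Korteweg–de Vries equation. The $L^2$-critical case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $H^1$ solutions of the $L^2$-critical generalized Korteweg–de Vries equation which blow up at a finite time $T$. Scaling shows that $\|u_x(t)\|_{L^2}$ grows at least like $(T-t)^{-1/3}$. Y. Martel and F. Merle proved that this self-similar rate is not attained when the mass is close to that of the soliton. We prove that it is never attained, whatever the mass: along a sequence of times, it is exceeded by a factor $c(\log|\log(T-t)|)^{1/3}$, where $c$ is an absolute constant. The proof combines the extraction of a leading profile, a weighted linearizability criterion, and a monotonicity formula in self-similar variables.

## 1. Introduction

We are interested in real-valued solutions of

$$\partial_t u+\partial_x(u_{xx}+u^5)=0\ ;\qquad u_{|t=0}=u_0\in H^1(\mathbb R).\tag{1.1}$$

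The flow preserves the mass and the energy,

$$M=\int u^2,\qquad E=\frac12\int u_x^2-\frac16\int u^6 .$$

The equation is $L^2$-critical: the symmetry $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x)$ leaves $M$ unchanged. Let $Q$ be the positive even $H^1$ solution of $Q''+Q^5=Q$. Solutions with $M<\int Q^2$ are global [22], while finite time blow up occurs above this threshold [19, 15]. If $u$ blows up at time $T$, the local theory and the scaling give

$$(T-t)\,\|u_x(t)\|_{L^2}^3\ge c(M)>0 .\tag{1.2}$$

Our aim is to decide whether (1.2) can be saturated.

**Definition 1.1.** A solution blowing up at time $T<\infty$ does so *at the self-similar rate* if $(T-t)\|u_x(t)\|_{L^2}^3$ is bounded on $[0,T)$.

For powers slightly larger than five, self-similar blow up exists and is stable [12]. Equation (1.1) itself has self-similar solutions, but they are not in $L^2$ [1]. For $M$ close to $\int Q^2$, Martel and Merle [14] proved that the left hand side of (1.2) goes to infinity. In that range of masses, the stable rate is $(T-t)^{-1}$ [16], other rates occur [17], and the slowest example known to us is $(T-t)^{-2/5}$ [18]. These works analyze solutions near the family of solitons. Below the threshold, a self-similar scenario is excluded in [10] through the coercivity of the energy. For large mass, special solutions have been constructed (see e.g. [3]), but to our knowledge (1.2) has remained the only general lower bound.

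We prove the following.

**Theorem 1.2.** *There is an absolute constant $c>0$ with the following property. Let $u$ be an $H^1$ solution of (1.1) which blows up at time $T<\infty$. There exist $t_0<T$ and $L_0=L_0(M)$ such that*

$$\sup_{t_1\le t\le t_2}(T-t)\,\|u_x(t)\|_{L^2}^3\ \ge\ c\,\log\log\frac{T-t_1}{T-t_2}\tag{1.3}$$

*whenever $t_0\le t_1<t_2<T$ and $\log\frac{T-t_1}{T-t_2}\ge L_0$. In particular,*

$$\limsup_{t\to T}\ \frac{(T-t)\,\|u_x(t)\|_{L^2}^3}{\log|\log(T-t)|}\ \ge\ c ,\tag{1.4}$$

*and no $H^1$ solution of (1.1) blows up at the self-similar rate.*

Our extraction step has a counterpart in the work of Carles and Keraani [2] on the $L^2$-critical Schrödinger equation. There, the nonlinearity is shown to matter only in the presence of concentrating profiles. The profiles are produced by a refined inequality and an exhaustion argument, and near a blow-up time their size is at most the self-similar one. We prove a similar concentration property for (1.1) and single out the rightmost profile. We then show that it cannot keep a self-similar size for long, because in a suitable weighted norm the solution is linearizable.

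**Notation.** We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$. Given $T$ and $x_0$, we set

$$\tau=T-t,\qquad s=-\log\tau,\qquad y=\frac{x-x_0}{\tau^{1/3}},\qquad u(t,x)=\tau^{-1/6}v(s,y).\tag{1.5}$$

Thus $\int v^2=M$ and $\|v_y\|_{L^2}=\tau^{1/3}\|u_x\|_{L^2}$.

**Definition 1.3 (Leading profile).** Let $\eta,\ell>0$. We say that $u$ has an *$(\eta,\ell)$-leading profile* at $x_0$ on $[s_1,s_2]$ if, for every $s\in[s_1,s_2]$:

- (i) $\|v_y(s)\|_{L^2}+\|v(s)\|_{L^6}^3\le3\eta\ell$;
- (ii) $\int_{|y|\le\ell^2/4}v(s)^2\ge\eta/2$;
- (iii) $\int_Jv(s)^2\le2\eta$ for every interval $J\subset[\ell^2/4,\infty)$ with $|J|\le100\,\ell^2e^{(s-s_1)/3}$.

Nothing is assumed about the shape of the profile, nor about the number of other profiles near it or to its left. Theorem 1.2 follows from the next two statements, in which $\eta>0$ is a sufficiently small absolute constant.

**Proposition 1.4 (Extraction).** *Let $u$ blow up at time $T$, and set $m=\lfloor M/\eta\rfloor+1$. There exist $t_0<T$ and $\ell_0(M)$ such that the following holds. Assume that $\ell\ge\ell_0(M)$, $t_0\le t_1<t_2<T$,*

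$$\tau^{1/3}\|u_x(t)\|_{L^2}\le\eta\ell\quad\text{on }[t_1,t_2],\tag{1.6}$$

*and $L:=\log\frac{T-t_1}{T-t_2}>23m$. Then $u$ has an $(\eta,\ell)$-leading profile at some point, on an interval of length at least $L/m-23$.*

**Proposition 1.5 (Lifetime).** *There exists $\ell_1(M)$ such that, if $\ell\ge\ell_1(M)$ and $u$ has an $(\eta,\ell)$-leading profile on $[s_1,s_2]$, then $s_2-s_1\le e^{26\ell^3}$.*

As an application, we obtain the concentration of mass in windows much smaller than the self-similar one. Concentration for (1.1) was first studied by Kenig, Ponce and Vega [9].

**Corollary 1.6.** *Let $u$ be as in Theorem 1.2. There exist $t_k\to T$, $x_k\in\mathbb R$ and*

$$0<\lambda_k\lesssim\Big(\frac{T-t_k}{\log|\log(T-t_k)|}\Big)^{1/3}$$

*such that $\lambda_k^{1/2}u(t_k,x_k+\lambda_k\,\cdot)$ converges weakly in $H^1$ to a function $V$ with $\|V\|_{L^2}\ge\|Q\|_{L^2}$.*

*Remark (Scope).* Estimate (1.3) bounds a supremum over a time interval. We do not prove that the left hand side of (1.2) tends to infinity, as [14] does near the threshold. We also do not claim that the double logarithm is optimal for (1.1).

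*Remark (Related results and ideas).*

- **The Schrödinger equation.** Merle and Raphaël [20] proved the log-log lower bound near the ground state. Kwak and Kwon [11] recently excluded the self-similar rate for general $L^2$ data, and obtained the log-log correction for radial data. As in [20], our double logarithm comes from an exponentially small flux of mass.
- **Monotonicity.** Localized mass and energy identities go back to Kato [7], and they are basic tools in the work of Martel and Merle (see [13, 16]). There, they show that the mass to the right of a soliton almost decreases. In our functional this mass has the opposite sign, and we bound the flux from below.
- **Unique continuation.** The sum of squares in Section 4 is a Carleman-type computation; compare with [4]. The use of unique continuation against self-similar concentration is due to Escauriaza, Seregin and Šverák [5] for the Navier–Stokes equations. Its quantitative form, summed over scales, appears in Tao's work [21].

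**Contents.** 2. Preliminary estimates. 3. Proof of Proposition 1.4: extraction of a profile. 4. A monotonicity formula. 5. Proof of Proposition 1.5: linearizability. 6. Blowing up solutions.

## 2. Preliminary estimates

We first collect known properties of (1.1). We then prove two refined Gagliardo–Nirenberg inequalities. In $H^1$, the first plays a role similar to that of the refined Strichartz estimate used in [2].

### 2.1. Classical facts

By [8], equation (1.1) is locally well-posed in $H^1$, with an existence time bounded from below in terms of $\|u_0\|_{H^1}$. Rescaling $u(t)$ so that its derivative has norm one yields (1.2). The flow is continuous in $H^1$ and preserves higher regularity. Hence, on compact subintervals of its lifespan, $u$ is a uniform limit in $H^1$ of $H^\infty$ solutions.

Let $g=g(x)$ be smooth and bounded, with bounded derivatives. For $H^\infty$ solutions, integration by parts gives

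$$\frac d{dt}\int gu^2=\int-3g'u_x^2+g'''u^2+\tfrac53g'u^6,\tag{2.1}$$

$$\frac d{dt}\int g\big(u_x^2-\tfrac13u^6\big)=\int-g'\big[(u_{xx}+u^5)^2+2u_{xx}^2-10u^4u_x^2\big]+g'''u_x^2 .\tag{2.2}$$

Identity (2.1) extends to $H^1$ solutions by approximation.

### 2.2. Refined Gagliardo–Nirenberg inequalities

On a bounded interval $J$ we have $\|f\|_{L^\infty}^2\le|J|^{-1}\|f\|_{L^2}^2+2\|f\|_{L^2}\|f'\|_{L^2}$. Therefore

$$\int_Jf^6\le8\Big(\int_Jf^2\Big)^2\Big(\int_Jf'^2+|J|^{-2}\int_Jf^2\Big).\tag{2.3}$$

Summing over a partition gives the first inequality.

**Lemma 2.1.** *Let $\Omega$ be $\mathbb R$ or a half-line, and $f\in H^1(\Omega)$. If $\int_Jf^2\le\mu$ for every interval $J\subset\Omega$ of length $\delta$, then*

$$\int_\Omega f^6\le8\mu^2\Big(\int_\Omega f'^2+\delta^{-2}\int_\Omega f^2\Big).$$

The second inequality has a Gaussian weight. The important point is that no integral of $A^2$ appears on its right hand side.

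**Lemma 2.2.** *Let $\nu>0$, $r_*\ge\sqrt\nu$ and $h(r)=e^{-r^2/(2\nu)}$. Let $A\in H^1(0,r_*)$ be nonnegative, and set $a=A/\sqrt h$. Assume that $\int_Ja^2\le\mu$ for every interval $J\subset[0,r_*]$ on which $\max h\le4\min h$. Then*

$$\int_0^{r_*}ha^6\lesssim\mu^2\int_0^{r_*}A'^2+\mu^3\Big(\frac{r_*}\nu\Big)^2h(r_*).$$

*Proof.* Set $H(r)=\int_0^rh^{-2}$. Since $r(r-\rho)\le r^2-\rho^2\le2r(r-\rho)$ for $0\le\rho\le r$, we have

$$H(r)h(r)^2\le\frac\nu r,\qquad H(r_*)h(r_*)^2\ge\frac\nu{4r_*}.$$

The first bound says that $(\log H)'\ge-(\log h)'$. So $h$ varies by a factor at most $4$ on any interval where $H$ does.

For $j\ge0$, define

$$J_j=\big\{2^{-j-1}\le H/H(r_*)\le2^{-j}\big\},\qquad X_j=\int_{J_j}ha^6=\int_{J_j}A^6h^{-2}.$$

The second bound gives $|J_0|\ge\nu/(8r_*)$. Applying (2.3) to $A$, we get

$$X_0\lesssim\mu^2\int_{J_0}A'^2+\mu^3(r_*/\nu)^2h(r_*).$$

Now let $j\ge1$ and $J=J_j\cup J_{j-1}$. There are two cases.

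If $\max_JA^6\le\frac32\min_JA^6$, then $X_j\le\frac34X_{j-1}$, because $\int_{J_j}h^{-2}=\frac12\int_{J_{j-1}}h^{-2}$.

Otherwise,

$$\max_JA^2\lesssim\max_JA^2-\min_JA^2\le2\|A\|_{L^2(J)}\|A'\|_{L^2(J)}.$$

Since $\|A\|_{L^2(J)}^2\le4\mu\min_Jh$, this yields

$$X_j\lesssim(\min_Jh)^{-2}\|A\|_{L^2(J)}^4\|A'\|_{L^2(J)}^2\lesssim\mu^2\int_JA'^2 .$$

In both cases, $X_j\le\frac34X_{j-1}+C\mu^2\int_{J_j\cup J_{j-1}}A'^2$. The series $\sum X_j$ converges because $A$ is bounded, and summing over $j$ proves the lemma. ∎

## 3. Proof of Proposition 1.4: extraction of a profile

Set $\varrho(t)=\ell^2\tau^{1/3}/8$. We take $t_0$ close to $T$ and $\ell_0$ large, so that in particular $6|E|\tau^{2/3}\le1\le\eta^2\ell^2$. The conservation of energy reads

$$\int u^6=3\int u_x^2-6E.\tag{3.1}$$

With (1.6), it gives $\int u^6\le4\eta^2\ell^2\tau^{-2/3}$ on $[t_1,t_2]$. This proves (i), for any choice of $x_0$.

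**Step 1. Existence of a profile.** Let $\delta_0=\varrho(t_2)$. Suppose that $u(t_2)$ has mass less than $\eta$ on every interval of length $\delta_0$. Since $8\eta^2\le1$, Lemma 2.1 and (3.1) give, at time $t_2$,

$$2\tau^{2/3}\|u_x\|_{L^2}^2\le6|E|\tau^{2/3}+64M\ell^{-4}.$$

This contradicts (1.2) if $t_0$ is close enough to $T$ and $\ell_0(M)$ is large enough. Hence, for every $\delta\ge\delta_0$, we may define

$$X(\delta)=\max\Big\{x\ ;\ \int_x^{x+\delta}u(t_2)^2\ge\eta\Big\}.$$

By maximality and continuity, every interval of length $\delta$ contained in $[X(\delta),\infty)$ carries a mass at most $\eta$ at time $t_2$.

**Step 2. Exhaustion.** Let $\delta_i=\delta_0e^{iL/(3m)}$ for $0\le i\le m$, so that $\delta_m=\varrho(t_1)$. If we had $X(\delta_{i+1})>X(\delta_i)+\delta_i$ for all $i<m$, the intervals $[X(\delta_i),X(\delta_i)+\delta_i]$ would be pairwise disjoint. Their total mass would be at least $(m+1)\eta>M$, which is impossible.

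So there is $i<m$ with $X(\delta_{i+1})\le X(\delta_i)+\delta_i$. Setting $x_0=X(\delta_i)$, we obtain

$$\int_{x_0}^{x_0+\delta_i}u(t_2)^2\ge\eta,\qquad\int_Ju(t_2)^2\le\eta\quad\text{if }J\subset[x_0+\delta_i,\infty),\ |J|\le\delta_{i+1}.\tag{3.2}$$

**Step 3. Propagation to earlier times.** Consider the times $t$ such that

$$\delta_i\le\varrho(t)\le\delta_{i+1}/1600 .$$

They lie in $[t_1,t_2]$. In the variable $s$ they form an interval $[s_1,s_2]$ of length $L/m-3\log1600\ge L/m-23$.

Fix such a time $t$, and write $\varrho=\varrho(t)$. Given an interval $J$, choose $0\le g\le1$ equal to $1$ on $J$, supported in the $\varrho$-neighborhood of $J$, and with $|g^{(j)}|\lesssim\varrho^{-j}$ for $j\le3$. Integrating (2.1) from $t$ to $t_2$, we find

$$\Big|\int gu(t)^2-\int gu(t_2)^2\Big|\lesssim\frac{\eta^2\ell^2\tau^{1/3}}\varrho+\frac{M\tau}{\varrho^3}\lesssim\eta^2+M\ell^{-6}.$$

For $\eta$ small and $\ell_0(M)$ large, the left hand side is therefore at most $\eta/2$.

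Take first $J=[x_0,x_0+\delta_i]$. Since $2\varrho=\ell^2\tau^{1/3}/4$, the first part of (3.2) gives (ii).

Take next $J\subset[x_0+2\varrho,\infty)$ with $|J|\le\delta_{i+1}/2$. The second part of (3.2) applies to the $\varrho$-neighborhood of $J$, so $\int_Ju(t)^2\le2\eta$. This is (iii), because $\delta_{i+1}/(2\tau^{1/3})=100\,\ell^2e^{(s-s_1)/3}$. ∎

## 4. A monotonicity formula

The functional below is suggested by geometric optics, although the proof does not use this picture. A linear wave with frequency $\xi$ has velocity $-3\xi^2$. Consider the curve $x=x_0+R\tau^{1/3}$. Slow waves are left behind on its right, where they add mass. Fast waves cross it from right to left, and remove energy. So the quantity

$$\tau^{2/3}\int_{\rm right}u_x^2-\frac R9\int_{\rm right}u^2$$

should decrease in both cases. We replace the sharp cut-off by a weight with a Gaussian tail, which reaches the profile.

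Let $\ell$ be large, and define

$$R=48\ell^2,\qquad\nu=48\ell,\qquad h(y)=e^{-(y-R)^2/(2\nu)},\qquad\sigma=\frac{h'}h=\ell-\frac y\nu,\qquad\kappa=\frac{\sigma^2}3+\frac y9,$$

$$\alpha(y)=\int_{-\infty}^yh,\qquad\beta(y)=-\int_{-\infty}^y\Big(\kappa+\frac1{6\ell}\Big)h .$$

These weights satisfy $0<\alpha\lesssim\ell^{1/2}$ and $|\beta|\lesssim\ell^{5/2}$. We set

$$\mathcal F(s)=\int\alpha\big(v_y^2-\tfrac13v^6\big)+\beta v^2,\qquad Dv=v_{yy}+\sigma v_y+\kappa v .$$

**Lemma 4.1.** *If $u$ is an $H^\infty$ solution, then*

$$-\frac{d\mathcal F}{ds}=\int3h(Dv)^2+p\,v_y^2+q\,v^2+\int hv^{10}-20hv^4v_y^2+\Big[\Big(\frac{8\kappa}3+\frac{13}{48\ell}\Big)h-\frac{2\alpha}9\Big]v^6,\tag{4.1}$$

*where*

$$p=\frac{2\alpha}3-\frac{13h}{24\ell},\qquad\frac qh=\frac{\sigma^2+y/3}{6\ell}-\frac\ell9+\frac{\sigma^2}{3\nu}-\frac1{6\ell\nu}-\frac4{3\nu^2}.$$

*Proof.* We have $\frac d{ds}=\tau\frac d{dt}$ and $\tau\partial_ty=y/3$. Written in terms of $u$, the first term of $\mathcal F$ carries a factor $\tau^{2/3}$. Hence (2.1) and (2.2) give $-d\mathcal F/ds=\mathcal L+\mathcal N$, with

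$$\mathcal L=\int3hv_{yy}^2+\Big(3\beta'-h''-\frac{yh}3+\frac{2\alpha}3\Big)v_y^2-\Big(\beta'''+\frac{y\beta'}3\Big)v^2,$$

$$\mathcal N=\int h\big(2v^5v_{yy}+v^{10}-10v^4v_y^2\big)+\Big(\frac{yh}9-\frac{5\beta'}3-\frac{2\alpha}9\Big)v^6 .$$

We shall use the relations

$$h''+\frac{yh}3=(3\kappa+\sigma')h,\qquad\sigma'=-\frac1\nu,\qquad\kappa'=\frac19-\frac{2\sigma}{3\nu},\qquad\kappa''=\frac2{3\nu^2}.$$

Since $\int2hv^5v_{yy}=\int-10hv^4v_y^2+\frac13h''v^6$, the term $\mathcal N$ equals the second integral in (4.1).

For $\mathcal L$, integration by parts yields

$$\int h(Dv)^2=\int hv_{yy}^2-(\sigma'+2\kappa)hv_y^2+\big(h\kappa^2+(h\kappa')'\big)v^2 .$$

Subtract three times this identity from $\mathcal L$, and recall that $\beta'=-(\kappa+\frac1{6\ell})h$. The remaining coefficients of $v_y^2$ and $v^2$ are, respectively,

$$\frac{2\alpha}3+\Big(2\sigma'-\frac1{2\ell}\Big)h\qquad\text{and}\qquad\Big(\frac\kappa{2\ell}+\Big(\kappa+\frac1{6\ell}\Big)\sigma'-\sigma\kappa'-2\kappa''\Big)h .$$

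The first one is $p$. Using $\sigma+y/\nu=\ell$, we see that the second one is $q$. ∎

**Lemma 4.2.** *If $\ell$ is large and $y\ge-\ell^2/2$, then*

$$\alpha\ge\frac{9h}{10\ell},\qquad p\ge\frac\alpha{16},\qquad q\ge\frac{\ell h}{40},\qquad\kappa>0 .$$

*Proof.* We have

$$\frac{\alpha(y)}{h(y)}=\int_0^\infty e^{-\sigma(y)\rho-\rho^2/(2\nu)}\,d\rho .\tag{4.2}$$

In the region considered, $\sigma\le97\ell/96$. For $\sigma=97\ell/96$, the product of $\ell$ and the integral (4.2) tends to $96/97$ as $\ell\to\infty$. This proves the first bound. The second follows, since $\frac23-\frac{13}{24}\cdot\frac{10}9>\frac1{16}$.

Next, $\sigma^2\ge\ell^2-y/24$, so

$$3\kappa=\sigma^2+\frac y3\ge\ell^2+\frac{7y}{24}\ge\frac{41}{48}\ell^2 .$$

Hence $\kappa>0$, and $q/h\ge\ell/32-C\ell^{-2}\ge\ell/40$. ∎

## 5. Proof of Proposition 1.5: linearizability

We may assume that $u$ is an $H^\infty$ solution. Indeed, close enough smooth approximations of $u$ satisfy (i)–(iii) with the bounds changed by at most a factor two, and this only affects the absolute constants below.

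Let

$$Z=\{y\ ;\ |y-R|\le R+\ell^2/2\},\qquad h_*=h(-\ell^2/2).$$

The left endpoint of $Z$ is $-\ell^2/2$, and $h\le h_*$ outside $Z$. The positive part of the dissipation is

$$\mathcal P(s)=\int_{\mathbb R}3h(Dv)^2+\int_{y\ge-\ell^2/2}\Big(\frac\alpha{16}v_y^2+\frac{\ell h}{40}v^2\Big).$$

From (i), we also have

$$\|v\|_{L^\infty}^4\le2\|v\|_{L^6}^3\|v_y\|_{L^2}\lesssim\eta^2\ell^2 .\tag{5.1}$$

The next lemma is our linearizability criterion. It shows that the unfavorable nonlinear terms of (4.1) are small compared with $\mathcal P$ in $Z$, even though the mass of the profile may be large.

**Lemma 5.1.** *For $s\in[s_1,s_2]$,*

$$\int_Zh\big(v^4v_y^2+\ell^2v^6\big)\lesssim\eta^2\mathcal P+\ell^4h_* .$$

*Proof.* Set $f=\sqrt h\,v$. Then

$$\sqrt h\,Dv=f_{yy}+k^2f,\qquad\text{where}\quad k^2=\kappa-\frac{\sigma^2}4-\frac{\sigma'}2=\frac{\sigma^2}{12}+\frac y9+\frac1{2\nu}.$$

On $Z$ we have $|\sigma|\le2\ell$, $\ell^2/36\le k^2\le12\ell^2$ and $|(k^2)'|\lesssim1$. Introduce the amplitudes

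$$A=\big(f^2+k^{-2}f_y^2\big)^{1/2},\qquad a=A/\sqrt h .$$

Since $f_y=\sqrt h\,(v_y+\sigma v/2)$, we have on $Z$

$$a^2\lesssim v^2+\ell^{-2}v_y^2\lesssim a^2 .\tag{5.2}$$

Differentiating $A^2$ gives

$$AA_y=k^{-2}f_y\,(f_{yy}+k^2f)-k'k^{-3}f_y^2 ,$$

so that $|A_y|\lesssim\ell^{-1}\sqrt h\,|Dv|+\ell^{-2}A$. By (5.2) and the first bound of Lemma 4.2, $\ell\int_ZA^2\lesssim\mathcal P$. Therefore

$$\ell^2\int_ZA_y^2\lesssim\mathcal P .\tag{5.3}$$

We now check that $a$ does not concentrate. Let $J\subset Z$ be an interval on which $\max h\le4\min h$.

- If $J\subset[\ell^2/4,\infty)$, then $\int_Jv^2\lesssim\eta$ by (iii), since $|Z|=97\ell^2$.
- Otherwise $|J|\le3/\ell$, because $\sigma\ge\ell/2$ for $y\le R/2$. Then $\int_Jv^2\lesssim\eta$ by (5.1).

Moreover, $\ell^{-2}\int v_y^2\lesssim\eta^2$ by (i). In view of (5.2), we get $\int_Ja^2\lesssim\eta$ in both cases.

Apply Lemma 2.2 on each half of $Z$, with $r=|y-R|$ and $r_*=R+\ell^2/2$. Since $r_*/\nu\lesssim\ell$, we obtain

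$$\int_Zha^6\lesssim\eta^2\int_ZA_y^2+\ell^2h_* .$$

By (5.2), the integral to be estimated is at most $C\ell^2\int_Zha^6$. The lemma follows from (5.3). ∎

We now bound the right hand side of (4.1) from below.

**The region $y<-\ell^2/2$.** Here $\sigma\ge\ell$, $|y|\lesssim\sigma^2$, and $\alpha\le h/\sigma$ by (4.2). So $|p|$, $|q|$ and the coefficient of $v^6$ are bounded in absolute value by $C\sigma^2h$. The function $\sigma^2h$ is increasing in $y$ in this region, hence at most $C\ell^2h_*$. By (i), these three terms contribute at least $-C(1+M)\ell^4h_*$.

**The term $hv^4v_y^2$ outside $Z$.** By (i) and (5.1), its integral is at most $C\ell^4h_*$.

**The term $\alpha v^6$ for $-\ell^2/2\le y\le R$.** Here $\sigma\ge0$, so $\alpha\lesssim\sqrt\nu\,h$ by (4.2). This term is thus covered by Lemma 5.1, as is the term $hv^4v_y^2$ on $Z$.

**The term $\alpha v^6$ for $y\ge R$.** Here $\frac12\alpha(\infty)\le\alpha\le\alpha(\infty)\lesssim\ell^{1/2}$. Lemma 2.1 and (iii) give

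$$\int_R^\infty\alpha v^6\lesssim\eta^2\mathcal P+Me^{-2(s-s_1)/3}.$$

By Lemma 4.2, the remaining terms of (4.1) add up to at least $\mathcal P$. Altogether,

$$-\frac{d\mathcal F}{ds}\ge(1-C\eta^2)\mathcal P-C(1+M)\ell^4h_*-CMe^{-2(s-s_1)/3}.$$

The constant $C$ is absolute. We fix $\eta$ small enough for Section 3, and such that $C\eta^2\le1/2$.

It remains to use the mass of the profile. Since $h$ is increasing on $(-\infty,R]$, property (ii) implies

$$\mathcal P\gtrsim\eta\,\ell\,h(-\ell^2/4).$$

We have $h(-\ell^2/4)\ge e^{-25\ell^3}$ by direct computation. We also have $h(-\ell^2/4)\ge e^{\ell^3/4}h_*$, because $\sigma\ge\ell$ for $y\le0$. Hence, for $\ell\ge\ell_1(M)$, the term in $h_*$ is absorbed and

$$-\frac{d\mathcal F}{ds}\ge e^{-25\ell^3}-CMe^{-2(s-s_1)/3}.$$

On the other hand, (i) and the bounds on $\alpha$ and $\beta$ give $|\mathcal F|\lesssim(1+M)\ell^3$. Integrating over $[s_1,s_2]$, we conclude that

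$$s_2-s_1\lesssim(1+M)\,\ell^3e^{25\ell^3}.$$

Increasing $\ell_1(M)$ if necessary, this gives $s_2-s_1\le e^{26\ell^3}$. ∎

## 6. Blowing up solutions

*Proof of Theorem 1.2.* Let $t_0$ and $m$ be as in Proposition 1.4. Set

$$L=\log\frac{T-t_1}{T-t_2},\qquad\ell^3=\frac{\log L}{27}.$$

If $L\ge L_0(M)$ with $L_0(M)$ large enough, then $\ell\ge\max(\ell_0,\ell_1)$ and

$$\frac Lm-23>L^{26/27}=e^{26\ell^3}.$$

By Propositions 1.4 and 1.5, (1.6) cannot hold. So there is $t\in[t_1,t_2]$ with

$$(T-t)\|u_x(t)\|_{L^2}^3>\eta^3\ell^3=\frac{\eta^3}{27}\log L .$$

This is (1.3), with $c=\eta^3/27$.

Now take $t_1=t_0$ and let $t_2\to T$. The corresponding times $t$ tend to $T$, since $\|u_x\|_{L^2}$ is bounded on compact subsets of $[0,T)$. Moreover,

$$\log L\sim\log|\log(T-t_2)|\ge\log|\log(T-t)| .$$

This proves (1.4). ∎

*Proof of Corollary 1.6.* We use the following consequence of the profile decomposition in $H^1$, due to Hmidi and Keraani [6, Theorem 1.1]. Let $(w_k)$ be bounded in $H^1(\mathbb R)$, with $\limsup\|w_k'\|_{L^2}\le K$ and $\limsup\|w_k\|_{L^6}\ge\mu>0$. Then, after translations and along a subsequence, $w_k$ converges weakly in $H^1$ to some $V$ with

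$$\|V\|_{L^2}\ge3^{-1/4}\mu^{3/2}K^{-1/2}\|Q\|_{L^2}.$$

By (1.4), there are times $t_k\to T$ such that $\lambda_k=\|u_x(t_k)\|_{L^2}^{-1}$ satisfies the bound of the corollary. The functions $w_k=\lambda_k^{1/2}u(t_k,\lambda_k\,\cdot)$ have mass $M$, and $\|w_k'\|_{L^2}=1$. By (3.1), $\int w_k^6=3-6\lambda_k^2E\to3$. The statement above applies with $K=1$ and $\mu=3^{1/6}$, and gives $\|V\|_{L^2}\ge\|Q\|_{L^2}$. ∎
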